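\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\MOM}{{\rm MOM}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
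\numberwithin{equation}{section}

\begin{document}

\title{Generic chaining in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an optimal admissible sequence for an arbitrary convex set in polynomial time. Let $K\subset\R^d$ be compact and convex, and assume only that linear functionals can be maximized on $K$. We give a randomized construction of maps $\pi_s:K\to K$ that take at most $2^{2^s}$ values, are computable in time polynomial in $d$ and $2^s$, and with high probability satisfy
\[
\sup_{t\in K}\sum_{s\geq 0}2^{s/2}\|t-\pi_st\|_2\leq c\,\E\sup_{t\in K}\inr{G,t}.
\]
The construction is based on adding noise, projecting back to the set, and repeating at a finer scale. The same mechanism yields a uniform mean estimator that attains the Gaussian error from $N$ heavy-tailed, corrupted observations and needs only $O(\log N)$ projections per query. It also computes the Bednorz--Lata{\l}a decomposition of a Bernoulli process in polynomial time.
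\end{abstract}

\maketitle

\section{Introduction}

Generic chaining grew out of the problem of deciding when a Gaussian process is bounded, and it gives a complete solution to that problem. Let $G$ be the standard Gaussian vector in $\R^d$, and for $T\subset\R^d$ set $w(T)=\E\sup_{t\in T}\inr{G,t}$. A sequence of sets $(T_s)_{s\geq0}$ is \emph{admissible} if $|T_0|=1$ and $|T_s|\leq2^{2^s}$. By Talagrand's majorizing measures theorem \cite{Tal87,TalBook}, there are an admissible sequence and maps $\pi_s:T\to T_s$ for which
\begin{equation}\label{eq:mm}
\sup_{t\in T}\sum_{s\geq0}2^{s/2}\|t-\pi_st\|_2\leq c\,w(T).
\end{equation}
Up to the value of $c$ no admissible sequence does better, and we call one that satisfies \eqref{eq:mm} \emph{optimal}.

In the classical applications the admissible sequence appears only inside a proof, so its existence is all that matters. The situation is different in the work of Bartl and Mendelson \cite{BM,BM2}, where it is a part of a statistical procedure. Let $F\subset L_2(\mu)$ be a centrally symmetric class of mean zero functions whose increments satisfy an $L_4-L_2$ norm equivalence, and let $u:\R\to\R$ satisfy a mild growth condition. Assuming that $L_2$ distances in $F$ are known up to a constant, they found a functional $\Psi$ of an independent sample $X_1,\dots,X_N$ for which, with probability at least $1-\delta$,
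\begin{equation}\label{eq:BM}
\sup_{f\in F}|\Psi(f)-\E u(f)|\lesssim R(F)\left(\frac{\E\sup_{f\in F}G_f}{\sqrt N}+d_F\sqrt{\frac{\log(1/\delta)}{N}}\right).
\end{equation}
Here $(G_f)_{f\in F}$ is the canonical Gaussian process, $d_F=\sup_{f\in F}\|f\|_{L_2}$, and $R(F)$ measures the growth of $u$ (see Example \ref{ex:BM}).

To evaluate $\Psi(f)$ one has to produce the chain $(\pi_sf)_{s\geq0}$. As pointed out in \cite[Remark 1.10 and Section 6]{BM}, no general way of doing so is known. This leads to the two questions studied here.

\begin{tcolorbox}
\begin{question}\label{qu:chain}
Is there an efficient construction of an optimal admissible sequence, and of the maps $\pi_s$, for an arbitrary convex set in $\R^d$?
\end{question}
\begin{question}\label{qu:mean}
Can the error \eqref{eq:BM} be attained by a feasible procedure?
\end{question}
\end{tcolorbox}

Explicit optimal admissible sequences are rare. Ellipsoids already require a nontrivial argument \cite{TalBook}, and the methods of \cite{vH1,vH2} rely on geometric information about the particular set. For a \emph{finite} metric space, Ding, Lee and Peres \cite{DLP} approximate the value of the best chaining, and Borst, Dadush, Olver and Sinha \cite{BDOS} construct it, in time polynomial in the number of points. For a convex body that means working with a net, whose cardinality is typically exponential in $d$. One may also settle for Dudley's entropy integral, as is suggested in \cite{BM}, but that can cost a factor of $\log d$ and still requires nets.

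As for Question \ref{qu:mean}, applying the Median of Means to each function separately is certainly feasible. However, the resulting bounds involve Rademacher averages \cite{LM,DL}, which can be much larger than the Gaussian ones. For instance, if $X$ is uniform on $\{\pm\sqrt d\,e_i\}$ and $N\leq d$, then $\E\|N^{-1/2}\sum_{i\leq N}\eps_iX_i\|_\infty\gtrsim\sqrt{d/N}$, while $\E\|G\|_\infty\sim\sqrt{\log (ed)}$.

We show that the answer to both questions is `yes', provided that one can optimize over the indexing set.

\subsection{Assumptions and the main results}

By an \emph{operation} we mean an elementary operation on real numbers, a draw from a standard one-dimensional distribution, or a call to an oracle. Oracles are deterministic Borel maps.

\begin{assumption}\label{ass:oracle}
The set $T\subset\R^d$ is compact and is not a singleton. One is given a map $\mathcal O:\R^d\to T$ for which $\inr{z,\mathcal O(z)}=\max_{t\in T}\inr{z,t}$ for every $z$. We set $K={\rm conv}(T)$.
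\end{assumption}

Such an oracle is available for finite sets and for the unit balls of the $\ell_p$ and Schatten norms. It is also available for exponentially large combinatorial families, like the perfect matchings or the spanning trees of a graph, and for linear images and Minkowski sums of all these sets.

A set of $2^{2^s}$ points is too large to be listed. What one can ask for is to name its points by strings of $2^s$ bits, to find the point that has a given name, and to find the name of $\pi_st$ when given $t$. Our main result achieves exactly that.

\begin{tcolorbox}
\begin{theorem}\label{thm:main}
There is an absolute constant $c$ for which the following holds. Under Assumption \ref{ass:oracle}, and for every $0<\beta<1/2$, there is a randomized construction of a point $t_0\in T$ and of maps
\[
{\rm Enc}_s:K\to\{0,1\}^{2^s},\qquad {\rm Dec}_s:\{0,1\}^{2^s}\to K,\qquad s\geq1,
\]
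such that:
\begin{enumerate}[(a)]
\item The number of operations needed to set up ${\rm Enc}_s$ and ${\rm Dec}_s$, or to evaluate them, is polynomial in $d$, $2^s$ and $\log(1/\beta)$. Randomness is used only in the set-up.
\item With probability at least $1-\beta$, the maps $\pi_0\equiv t_0$ and $\pi_s={\rm Dec}_s\circ{\rm Enc}_s$ satisfy
\[
\sup_{t\in K}\sum_{s\geq0}2^{s/2}\|t-\pi_st\|_2\leq c\,w(T).
\]
\end{enumerate}
\end{theorem}
\end{tcolorbox}

\begin{remark}
Once $2^s\geq c\,d\log(ed)$, rounding to a grid is good enough, so every nontrivial level is handled in time polynomial in $d$. If nearest points in $T$ can be computed, one may move the sequence from $K$ into $T$, losing a factor of $2$ for $t\in T$. The proof of Theorem \ref{thm:main} does not use the majorizing measures theorem.
\end{remark}

Theorem \ref{thm:main} supplies the input that the estimator of \cite{BM} needs. The idea behind it also leads to a much faster estimator, which uses no admissible sequence and does not require convexity.

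\begin{definition}
Let $A\subset\R^d$ be compact and $\theta\geq0$. A \emph{$\theta$-projection} onto $A$ is a Borel map $P_\theta:\R^d\to A$ for which $\|y-P_\theta y\|_2^2\leq\min_{h\in A}\|y-h\|_2^2+\theta^2$ for every $y$.
\end{definition}

\begin{assumption}\label{ass:class}
The set $T\subset\R^d$ is compact, $0\in T$, and one is given $\theta$-projections onto $T$ for $\theta>0$ and a positive number $D\geq\sup_{t\in T}\|t\|_2$. The functions $(\xi_t)_{t\in T}$ on $(\Omega,\mu)$ are jointly measurable and can be evaluated, $\xi_0=0$, and for some unknown $R$,
\[
\|\xi_t-\xi_{t'}\|_{L_2}\leq R\|t-t'\|_2\qquad\text{for every }t,t'\in T.
\]
\end{assumption}

Let $X_1,\dots,X_N$ be independent with law $\mu$. The statistician observes $\widetilde X_1,\dots,\widetilde X_N$, obtained after an adversary has replaced at most $\eta N$ of the points. The procedure uses a \emph{seed} $\omega$, which consists of $J=\lceil\log_2(2N)\rceil$ independent copies of $G$ and is independent of $X_1,\dots,X_N$.

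\begin{tcolorbox}
\begin{theorem}\label{thm:mean}
There is an absolute constant $c$ for which the following holds. Under Assumption \ref{ass:class}, let $0<\delta<1$ and $0\leq\eta\leq1$, and set
\[
\mathcal E=cR\left(\frac{w(T)}{\sqrt N}+D\sqrt{\frac{\log(2/\delta)}{N}}+D\sqrt\eta\right).
\]
There is a procedure $\Psi_\omega(t)$ that uses $J$ projections, $NJ$ function evaluations and $O((N+d)J)$ other operations, such that:
\begin{enumerate}[(a)]
\item With $\mu^{\otimes N}$-probability at least $1-\delta$, for every $t\in T$ there is a set of seeds of probability at least $3/4$ on which $|\Psi_\omega(t)-\E\xi_t|\leq\mathcal E$, whatever the adversary does.
\item There is a procedure $\overline\Psi$, which takes the median of $O(d\log(2dN)+\log(2/\delta))$ runs of $\Psi$ with seeds that are drawn once, for which, with probability at least $1-2\delta$,
\[
\sup_{t\in T}|\overline\Psi(t)-\E\xi_t|\leq2\mathcal E.
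\]
\end{enumerate}
\end{theorem}
\end{tcolorbox}

The event in (a) is the same for all $t$. Thus $t$ may be chosen after seeing the data, and the median of $O(\log(1/\beta))$ runs with fresh seeds improves $3/4$ to $1-\beta$. If $T$ is convex, all the projections in one run can be implemented by $O(N^3)$ calls to $\mathcal O$, regardless of the dimension.

\begin{example}\label{ex:BM}
In the setting of \cite{BM}, $\|f-h\|_{L_4}\leq L\|f-h\|_{L_2}$ on $F\cup\{0\}$. Also, $u(0)=0$ and $|u(a)-u(a')|\leq v(|a|+|a'|)|a-a'|$ for an increasing function $v$, and $R(F)=\sup_{f\in F}\|v(2|f|)\|_{L_4}$. Suppose that the information on distances is given in Euclidean form: $F\cup\{0\}=\{f_t:t\in T\}$, $f_0=0$, and
\[
\kappa^{-1}\|f_t-f_{t'}\|_{L_2}\leq\|t-t'\|_2\leq\kappa\|f_t-f_{t'}\|_{L_2}.
\]
For linear functionals it suffices to know the covariance up to a constant. By H\"older's inequality, $\xi_t=u(f_t)$ satisfies the increment condition with $R=2\kappa LR(F)$. Moreover, $\sup_{t\in T}\|t\|_2\leq\kappa d_F$, and $w(T)\leq\kappa\,\E\sup_{f\in F}G_f$ by the Sudakov--Fernique inequality. Hence Theorem \ref{thm:mean} gives \eqref{eq:BM}, as well as its version for corrupted samples \cite[Theorem 5.1]{BM}.
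\end{example}

Our last result concerns Bernoulli processes, which control empirical processes through symmetrization. Set $b(T)=\E\sup_{t\in T}\sum_{i\leq d}\eps_it(i)$, where the $\eps_i$ are independent random signs. Confirming a conjecture of Talagrand, Bednorz and Lata{\l}a \cite{BL} proved that $T\subset T_1+T_2$ for some sets that satisfy $\sup_{t\in T_1}\|t\|_1+w(T_2)\lesssim b(T)$. That decomposition can be computed as well.

\begin{tcolorbox}
\begin{theorem}\label{thm:bernoulli}
There is an absolute constant $c$ for which the following holds. Under Assumption \ref{ass:oracle}, and for every $0<\beta<1/2$, there is a randomized construction of a map $\Theta:K\to\R^d$ for which, with probability at least $1-\beta$,
\[
\sup_{t\in K}\|t-\Theta t\|_1+w(\Theta(K))\leq c\,b(T).
\]
The number of operations needed to set up $\Theta$, or to evaluate it, is polynomial in $d$ and $\log(1/\beta)$. Randomness is used only in the set-up.
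\end{theorem}
\end{tcolorbox}

The proof of Theorem \ref{thm:bernoulli} does not use the Bednorz--Lata{\l}a theorem.

\vspace{0.5em}
Let us indicate which ingredients are known. Pathak and Zhivotovskiy \cite{PZ} expressed $w(T)$ as an integral of the error of the least squares estimator over all noise levels; Lemma \ref{lem:area} is a discrete form of their identity. Zadik \cite{Zadik} used such an identity in a Bayesian proof of the majorizing measures theorem. The use of Cauchy noise for Bernoulli processes is due to Liu and Zadik \cite{LZ}, and Lemma \ref{lem:cauchy} is a variant of their area inequality. These proofs proceed through a prior on $T$ and a minimax argument, and they do not give an efficient construction. Another short proof of the Bednorz--Lata{\l}a theorem appears in \cite{BMM}, and \cite{LZ} reports a further one, produced by a model at OpenAI, which we have not seen.

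The new point here is to use the least squares estimator \emph{sequentially}. The estimate of $t$ at one noise level is accurate enough to describe an observation of $t$ at the next level with few bits, and the identity of \cite{PZ} bounds the total cost. The one-bit step that implements this resembles the estimator of Plan, Vershynin and Yudovina \cite{PVY} and the adaptive scheme of \cite{BFNPW}. Gaussian perturbations were used for mean estimation, at a single scale, by Catoni and Giulini \cite{CG}. For connections between chaining, relative entropy and codes, see \cite{AB,CR}.

\vspace{1em}
\noindent
\emph{Notation:} The letters $c,c_1,\dots$ stand for positive absolute constants whose values may differ from line to line, and $c(p)$ depends only on $p$. The relation $x\lesssim y$ means $x\leq cy$, and $x\sim y$ means $x\lesssim y\lesssim x$. The $i$-th coordinate of a vector $x$ is $x(i)$, and $B(t,r)$ is the closed Euclidean ball.

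\section{Preliminaries}\label{sec:pre}

Both $w$ and $b$ are invariant under translations and under passing to the convex hull, and $b(T)\lesssim w(T)$. By the contraction principle \cite{LT}, if $\zeta$ has independent symmetric coordinates with values in $[-1,1]$, then $\E\sup_{t\in T}\inr{\zeta,t}\leq b(T)$.

We will use the chain rule for the relative entropy, and the inequality
\begin{equation}\label{eq:gibbs}
\E_{\PP}\,\phi\leq\KL(\PP\,|\,\QQ)+\log\E_{\QQ}\,e^\phi,
\end{equation}
which holds for every bounded measurable $\phi$.

\subsection{Using the oracle}

The first task is to find the scale of $T$.

\begin{lemma}\label{lem:scale}
Under Assumption \ref{ass:oracle}, $O(\log(1/\beta))$ calls to $\mathcal O$ suffice to find a number $D$ for which, with probability at least $1-\beta/2$, $\diam(T)\leq D\leq48\,b(T)$.
\end{lemma}

\begin{proof}
Let $U$ be uniform on $[-1,1]^d$ and set $W=\sup_{t,t'\in T}\inr{U,t-t'}$. Since $\E W\leq2b(T)$, we have $\PP(W>8b(T))\leq1/4$. By Ball's cube slicing theorem \cite{Ball}, for every unit vector $e$ the density of $\inr{U,e}$ is at most $1/\sqrt2$. Hence $\PP(W<\diam(T)/6)\leq1/4$. By Hoeffding's inequality, six times the median of $O(\log(1/\beta))$ independent copies of $W$ is a valid choice of $D$.
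\end{proof}

In the proofs of Theorems \ref{thm:main} and \ref{thm:bernoulli} we condition on this event, translate $T$ by a point returned by the oracle, and divide by $D$. Thus we may assume there that
\begin{equation}\label{eq:normal}
0\in T\qquad\text{and}\qquad\diam(K)\leq1\lesssim b(T)\lesssim w(T).
\end{equation}
Every loop in our algorithms has a prescribed maximal length, so the running times do not depend on that event.

Next, recall the Frank--Wolfe method (see, e.g., \cite{Jaggi}). Let $\phi$ be convex with a $\Lambda$-Lipschitz gradient, let $h_0\in K$, and set $h_{n+1}=h_n+\frac2{n+2}\big(\mathcal O(-\nabla\phi(h_n))-h_n\big)$. Then $h_n\in K$, and for $n\geq1$,
\begin{equation}\label{eq:FW}
\phi(h_n)-\min_K\phi\leq\frac{2\Lambda\,\diam^2(K)}{n+2}.
\end{equation}
In particular, a $\theta$-projection $P_\theta$ onto $K$ costs $O(1+\diam^2(K)/\theta^2)$ calls to $\mathcal O$. The exact projection $P$ onto $K$ is $1$-Lipschitz and satisfies $\|y-h\|_2^2\geq\|y-Py\|_2^2+\|h-Py\|_2^2$ for $h\in K$. Therefore
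\begin{equation}\label{eq:approx}
\|P_\theta y-Py\|_2\leq\theta.
\end{equation}

\subsection{Adding noise and projecting}

The Gaussian width enters the proofs of Theorems \ref{thm:main} and \ref{thm:mean} through the following estimate.

\begin{lemma}\label{lem:area}
Let $A\subset\R^d$ be compact, let $\sigma_j=2^{-j}\sigma_0>0$, and let $P_{\theta_j}$ be $\theta_j$-projections onto $A$. Then for every $t\in A$,
\[
\sum_{j\geq0}\frac{\E\|P_{\theta_j}(t+\sigma_jG)-t\|_2^2}{\sigma_j}\leq4w(A)+2\sum_{j\geq0}\frac{\theta_j^2}{\sigma_j}.
\]
\end{lemma}

\begin{proof}
Fix $g\in\R^d$ and set
\begin{equation}\label{eq:V}
V(\sigma)=\max_{h\in A}\left(\inr{g,h-t}-\frac{\|h-t\|_2^2}{2\sigma}\right).
\end{equation}
Clearly $0\leq V(\sigma)\leq\max_{h\in A}\inr{g,h-t}$. The expression being maximized is equal to $(\sigma^2\|g\|_2^2-\|t+\sigma g-h\|_2^2)/(2\sigma)$. Therefore $h_j=P_{\theta_j}(t+\sigma_jg)$ attains $V(\sigma_j)$ up to an error of $\theta_j^2/(2\sigma_j)$. Using $h_j$ as a candidate for $V(2\sigma_j)$,
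\[
V(2\sigma_j)-V(\sigma_j)\geq\frac{\|h_j-t\|_2^2}{4\sigma_j}-\frac{\theta_j^2}{2\sigma_j}.
\]
The left-hand sides telescope, and the claim follows by integrating with respect to $g$.
\end{proof}

Let $P$ be an exact projection onto $A$, and put
\[
\rho_t(\sigma)=\big(\E\|P(t+\sigma G)-t\|_2^2\big)^{1/2}.
\]
Then $\rho_t(\sigma)\leq2\sigma\sqrt d$, and $\rho_t$ is nondecreasing. Indeed, if $h,h'$ are maximizers in \eqref{eq:V} for $\sigma<\sigma'$, then adding the two optimality inequalities shows that $(\frac1\sigma-\frac1{\sigma'})(\|h'-t\|_2^2-\|h-t\|_2^2)\geq0$.

The next statement is not needed later, but it shows the mechanism in its simplest form: a projected random walk with halving steps generates a majorizing measure.

\begin{proposition}
Assume that $0\in A$, let $\sigma_j=2^{-j}\diam(A)>0$, and let $G_1,G_2,\dots$ be independent copies of $G$. Set $U_0=0$, $U_j=P(U_{j-1}+\sigma_jG_j)$ and $\nu=\sum_{j\geq1}2^{-j}{\rm Law}(U_j)$. Then
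\[
\sup_{t\in A}\int_0^\infty\sqrt{\log\frac1{\nu(B(t,r))}}\,dr\lesssim w(A).
\]
\end{proposition}

\begin{proof}
Fix $t$, put $\rho_0=\diam(A)$, and put $\rho_j=\rho_t(\sigma_j)$ for $j\geq1$. Let $\QQ$ be the law of $(U_{i-1}+\sigma_iG_i)_{i\leq j}$ and let $\PP_t$ be the law of $(t+\sigma_iG_i)_{i\leq j}$. By the chain rule, $\KL(\PP_t|\QQ)\leq\frac12\sum_{i\leq j}\rho_{i-1}^2/\sigma_i^2$.

The event $E=\{(y_i)_{i\leq j}:\|Py_j-t\|_2\leq2\rho_j\}$ satisfies $\PP_t(E)\geq3/4$. Applying \eqref{eq:gibbs} to $\phi=\log(1/\QQ(E))\ind_E$,
\[
\ell_j:=\log\frac1{\nu(B(t,2\rho_j))}\leq j+\log\frac1{\QQ(E)}\lesssim j+\sum_{i=1}^j\frac{\rho_{i-1}^2}{\sigma_i^2}.
\]
Since $\rho_j$ decreases to $0$, the integral is at most
\[
\sum_{j\geq1}2\rho_{j-1}\sqrt{\ell_j}\leq\sum_{j\geq1}\Big(\frac{\rho_{j-1}^2}{\sigma_j}+\sigma_j\ell_j\Big)\lesssim\diam(A)+\sum_{j\geq1}\frac{\rho_j^2}{\sigma_j}\lesssim w(A),
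\]
by Lemma \ref{lem:area}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Assume \eqref{eq:normal}, set $t_0=0$, and let $r_j=2^{-j}$. In this section $P$, $P_\theta$ and $\rho_t$ refer to the convex set $K$. We first build a random code that works for a fixed point, and then make it work for all points at once.

\subsection{The price of halving the error}

For $t\in K$ and $j\geq0$, let $\lambda_j(t)$ be the smallest $\lambda\in\{1,2,4,\dots\}$ for which $\rho_t(1/\lambda)\leq r_j/20$, and set
\[
k_j(t)=900+\lceil2r_j^2\lambda_j^2(t)\rceil.
\]
We will see that $O(k_j(t))$ bits suffice to improve an approximation of $t$ from $r_j$ to $r_{j+1}$. These numbers are used only in the analysis.

\begin{lemma}\label{lem:price}
For every $t\in K$, $\sum_{j\geq0}r_j\sqrt{k_j(t)}\lesssim w(T)$.
\end{lemma}

\begin{proof}
Since $\rho_t$ is nondecreasing, $\lambda_j(t)=1+\sum_{i\geq0}2^i\ind_{\{r_j<20\rho_t(2^{-i})\}}$. Exchanging the order of summation and using Lemma \ref{lem:area} for exact projections,
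\[
\sum_{j\geq0}r_j^2\lambda_j(t)\lesssim1+\sum_{i\geq0}2^i\rho_t^2(2^{-i})\leq1+4w(T).
\]
The claim follows because $\sqrt{k_j(t)}\lesssim1+r_j\lambda_j(t)$ and $1\lesssim w(T)$.
\end{proof}

In this section a \emph{seed} is a family $\omega=(g_{j,k,l})$, with $j\geq0$ and $1\leq l\leq k$, of independent copies of $G$. An \emph{instruction} is a triple $(k,q,\eps)$ with $k\geq1$, $q\in\{0,\dots,31\}$ and $\eps\in\{-1,1\}^k$. When it is executed at stage $j$, it moves a point $h\in K$ to
\begin{equation}\label{eq:step}
h'=P_{r_j/20}(y),\qquad\text{where}\quad y=h+\frac{qr_j}{20}\sqrt{\frac\pi2}\cdot\frac1k\sum_{l=1}^k\eps_l\,g_{j,k,l}.
\end{equation}
If $\|x-h\|_2\leq r_j$, the \emph{$k$-th attempt to reach $x$} is the instruction $(k,q,\eps)$ given by
\[
q=\lceil20\|x-h\|_2/r_j\rceil,\qquad\eps_l={\rm sign}\inr{g_{j,k,l},x-h},
\]
where ${\rm sign}(0)=1$. The attempt \emph{succeeds} if $\|x-h'\|_2\leq r_{j+1}$.

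\begin{lemma}\label{lem:step}
Let $t,h\in K$ and $x\in\R^d$ satisfy $\|x-t\|_2\leq r_j/40$ and $\|x-h\|_2\leq r_j$. If $k\geq k_j(t)$, then at stage $j$ the $k$-th attempt to reach $x$ succeeds with probability at least $1/2$.
\end{lemma}

\begin{proof}
Write $r=r_j$, $g_l=g_{j,k,l}$, $a=qr/20$ and $\sigma=a\sqrt{\pi/(2k)}$. Then $a\leq r$ and $0\leq a-\|x-h\|_2\leq r/20$. Also $\sigma\leq r\sqrt{2/k}\leq1/\lambda_j(t)$, and therefore $\rho_t(\sigma)\leq r/20$.

We claim that there is a standard Gaussian vector $G$ for which
\begin{equation}\label{eq:simulate}
\E\|y-(x+\sigma G)\|_2\leq r/10.
\end{equation}
If $x=h$ then $y=x$ and $\sigma=0$, and there is nothing to prove. Otherwise, let $e=(x-h)/\|x-h\|_2$ and let $g_l^\perp$ be the component of $g_l$ orthogonal to $e$. The signs $\eps_l$ are independent of these components, so $k^{-1/2}\sum_l\eps_lg_l^\perp$ is a standard Gaussian vector in $e^\perp$. Set $G=k^{-1/2}\sum_l\eps_lg_l^\perp+\gamma e$ for an independent standard Gaussian variable $\gamma$. Then $y=x+\sigma G+\zeta e$, where
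\[
\zeta=a\sqrt{\frac\pi2}\cdot\frac1k\sum_{l=1}^k|\inr{g_l,e}|-\|x-h\|_2-\sigma\gamma.
\]
The mean of $\zeta$ is $a-\|x-h\|_2\in[0,r/20]$. Its variance is $a^2(\pi-1)/k$, which is at most $(r/20)^2$ because $k\geq900$. This proves \eqref{eq:simulate}.

By \eqref{eq:approx}, and since $P$ is $1$-Lipschitz,
\[
\|h'-x\|_2\leq\frac r{20}+\|y-(x+\sigma G)\|_2+\|P(t+\sigma G)-t\|_2+2\|x-t\|_2.
\]
Hence $\E\|h'-x\|_2\leq\frac r{20}+\frac r{10}+\frac r{20}+\frac r{20}=\frac r4$, and the claim follows from Markov's inequality.
\end{proof}

\subsection{A code for a single point}

Fix $s\geq1$ and set $n=2^{s-1}$. An instruction $(k,q,\eps)$ is written as $k-1$ ones and a zero, followed by five bits for $q$ and $k$ bits for $\eps$. This takes $2k+5\leq7k$ bits.

The decoder ${\rm dec}_\omega:\{0,1\}^n\to K$ starts at the origin. It reads instructions from left to right and executes them at stages $0,1,2,\dots$. It stops after $s$ instructions, or when no complete instruction is left, and returns the current point.

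The encoder ${\rm enc}_\omega$ receives $x$ with $\|x\|_2\leq1=r_0$, and also starts at the origin. At stage $j$ it makes the attempts $k=1,2,\dots$ to reach $x$, and writes down and executes the first one that succeeds. It stops after $s$ stages, or as soon as the next attempt would not fit in what remains of the $n$ bits. The remaining bits are set to $1$.

A string of ones contains no complete instruction, so ${\rm dec}_\omega({\rm enc}_\omega(x))$ is the last point reached by the encoder. Both maps use only the vectors $g_{j,k,l}$ with $j<s$ and $k\leq n$. Each computes at most $n$ projections, and each projection costs $O(4^s)$ calls to $\mathcal O$.

Let $J_s(t)$ be the largest $J\in\{0,\dots,s\}$ for which $56\sum_{j<J}k_j(t)\leq2^{s-1}$, and set $e_s(t)=2^{-J_s(t)}$.

\begin{lemma}\label{lem:code}
Let $t\in K$. Then
\begin{equation}\label{eq:sum-e}
\sum_{s\geq1}2^{s/2}e_s(t)\lesssim w(T).
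\end{equation}
Moreover, if $\|x\|_2\leq1$ and $\|x-t\|_2\leq r_s/40$, then with probability at least $3/4$,
\[
\|{\rm dec}_\omega({\rm enc}_\omega(x))-x\|_2\leq e_s(t).
\]
\end{lemma}

\begin{proof}
The levels at which $J_s(t)=s$ contribute at most $\sum_s2^{-s/2}\lesssim1$ to the sum. If $J_s(t)=j<s$, then $2^s<112\sum_{i\leq j}k_i(t)$. Therefore the other levels contribute at most
\[
c\sum_{j\geq0}r_j\Big(\sum_{i\leq j}k_i(t)\Big)^{1/2}\leq2c\sum_{i\geq0}r_i\sqrt{k_i(t)},
\]
and \eqref{eq:sum-e} follows from Lemma \ref{lem:price}.

For the second part, run the encoder with no limit on the number of bits. Conditionally on the earlier stages, the attempts at a stage $j<s$ are independent. By Lemma \ref{lem:step}, the index of the first successful one has mean at most $k_j(t)+1\leq2k_j(t)$. The expected length of the first $J_s(t)$ instructions is thus at most $14\sum_{j<J_s(t)}k_j(t)\leq n/4$, and with probability at least $3/4$ they fit in $n$ bits. In that case the actual encoder completes at least $J_s(t)$ stages, and its error is at most $2^{-J_s(t)}$.
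\end{proof}

\subsection{From a single point to all of $K$}

We use several independent seeds, in the spirit of Newman's argument \cite{Newman}.

Let $[t]$ be obtained from $t\in K$ by rounding each coordinate towards zero to a multiple of $r_s/(40\sqrt d)$. Then $\|[t]\|_2\leq1$ and $\|[t]-t\|_2\leq r_s/40$, and $[t]$ takes at most $\Gamma_s=(81\cdot2^s\sqrt d)^d$ values. Draw independent seeds $\omega_1,\dots,\omega_M$, where
\[
M=\lceil8\log(2^{s+1}\Gamma_s/\beta)\rceil.
\]

For each possible value $x$, apply Lemma \ref{lem:code} with a point $t$ that minimizes $e_s(t)$ subject to $[t]=x$; the minimum is attained because $e_s$ takes finitely many values. By Hoeffding's inequality, the probability that fewer than $M/2$ of the seeds satisfy the conclusion of the lemma is at most $e^{-M/8}$. Take the union bound over $x$ and $s$, and recall that $r_s\leq e_s(t)$. It follows that with probability at least $1-\beta/2$, for every $s\geq1$ and every $t\in K$,
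\begin{equation}\label{eq:majority}
\big|\big\{m\leq M:\|{\rm dec}_{\omega_m}({\rm enc}_{\omega_m}([t]))-t\|_2\leq2e_s(t)\big\}\big|\geq M/2.
\end{equation}
From here on we work on that event.

Let $\mathcal I=\{1,\dots,M\}\times\{0,1\}^n$, and for $i=(m,\tau)\in\mathcal I$ set $z_i={\rm dec}_{\omega_m}(\tau)$. Among the $M$ indices $(m,{\rm enc}_{\omega_m}([t]))$, let $i(t)$ be the first one that minimizes $\|z_i-t\|_2$. By \eqref{eq:majority}, $\|z_{i(t)}-t\|_2\leq2e_s(t)$.

\vspace{0.5em}
\noindent\emph{Case 1: $M\leq2^n$.} An element of $\mathcal I$ can be written using $2n=2^s$ bits. Set ${\rm Enc}_s(t)=i(t)$ and ${\rm Dec}_s(i)=z_i$.

\vspace{0.5em}
\noindent\emph{Case 2: $M>2^n$.} Now one cannot afford to name the seed. However, $|\mathcal I|\leq M^2$, so all the points $z_i$ can be listed and then thinned by a Vitali-type selection.

For $i\in\mathcal I$, let $\varrho_i$ be the smallest radius for which
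\[
B_i=\{i'\in\mathcal I:\|z_{i'}-z_i\|_2\leq\varrho_i\}
\]
has at least $M/2$ elements. Go through $\mathcal I$ in nondecreasing order of $\varrho_i$, and keep $i$ if $B_i$ is disjoint from $B_{i'}$ for every $i'$ kept so far. At most $2|\mathcal I|/M=2^{n+1}\leq2^{2^s}$ indices are kept. Name them by strings of $2^s$ bits. Let ${\rm Dec}_s$ return the corresponding point, and let ${\rm Enc}_s(t)$ be the name of a kept point that is nearest to $t$.

For every $i\in\mathcal I$ there is a kept index $i'$ with $\varrho_{i'}\leq\varrho_i$ and $B_i\cap B_{i'}\neq\emptyset$, and then $\|z_i-z_{i'}\|_2\leq2\varrho_i$. By \eqref{eq:majority}, $\varrho_{i(t)}\leq4e_s(t)$. Hence some kept point is within $10e_s(t)$ of $t$.

\vspace{0.5em}
In both cases unused strings are decoded as $0$, and $\|t-\pi_st\|_2\leq10e_s(t)$ for every $t\in K$. Since $\|t-\pi_0t\|_2\leq1$, part (b) follows from \eqref{eq:sum-e}. The number of operations is polynomial in $d$, $2^s$ and $M$, and $M\lesssim d(s+\log d)+\log(1/\beta)$. This proves part (a).
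\qed

\section{Uniform mean estimation and adversarial corruption}\label{sec:mean}

Here we prove Theorem \ref{thm:mean}. For $m\leq N$, split $\{1,\dots,N\}$ into $m$ blocks, each of cardinality at least $\lfloor N/m\rfloor$. Let $\MOM_m(h)$ be a median of the $m$ block averages of $(h(\widetilde X_i))_{i=1}^N$. For $m>N$ set $\MOM_m(h)=0$.

If $m\leq N$, say that the pair $(h,m)$ is \emph{bad} if on at least $m/4$ of the blocks, the average of the uncorrupted values $h(X_i)$ differs from $\E h$ by more than $8\|h\|_{L_2}\sqrt{m/N}$. Pairs with $m>N$ are never bad. The following standard fact is proved in Appendix \ref{sec:MOM}.

\begin{lemma}\label{lem:MOM}
A fixed pair $(h,m)$ is bad with probability at most $e^{-m/12}$. If it is not bad and $m\geq4\eta N$, then $|\MOM_m(h)-\E h|\leq8\|h\|_{L_2}\sqrt{m/N}$.
\end{lemma}

Set $\ell=\log(10^4/\delta)+\eta N$ and $\sigma_j=2^{-j}D/\sqrt\ell$, and recall that $\omega=(G_1,\dots,G_J)$.

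\begin{tcolorbox}
Given $t\in T$, put $t_0=0$, and for $1\leq j\leq J$ set
\[
t_j=P_{\sigma_j}(t+\sigma_jG_j),\qquad I_j=\sum_{i=1}^j\frac{\|t-t_{i-1}\|_2^2}{\sigma_i^2},\qquad m_j=\lceil24(\ell+j+I_j)\rceil.
\]
With $h_j=\xi_{t_j}-\xi_{t_{j-1}}$, the estimator is
\[
\Psi_\omega(t)=\sum_{j=1}^J\MOM_{m_j}(h_j).
\]
\end{tcolorbox}

Medians can be found in linear time, so the number of operations is as claimed. If $\ell>N$ then $\Psi_\omega=0$ and nothing has to be computed. Otherwise $\sigma_J\gtrsim DN^{-3/2}$, which by \eqref{eq:FW} accounts for the $O(N^3)$ oracle calls mentioned in the introduction.

The links $h_j$ do not belong to a finite set, so the union bound is not available. It is replaced by a comparison with a random walk that does not depend on $t$.

\begin{lemma}\label{lem:links}
With $\mu^{\otimes N}$-probability at least $1-\delta$, for every $t\in T$,
\[
\PP_\omega\big((h_j,m_j)\text{ is bad for some }j\leq J\big)\leq1/10.
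\]
\end{lemma}

\begin{proof}
For $y=(y_1,\dots,y_J)\in(\R^d)^J$ set $t_0=0$ and $t_j=P_{\sigma_j}(y_j)$. In this way $h_j$ is a function of $y$ alone, while $I_j$ and $m_j$ are functions of $y$ and $t$. Let $\PP_t$ be the law of $y$ when $y_j=t+\sigma_jG_j$, and let $\QQ$ be its law when $y_j=t_{j-1}+\sigma_jG_j$. Consider the following function of the sample:
\[
W=\sum_{j=1}^J\sum_{m=1}^Ne^{-j+m/24}\,\QQ\big((h_j,m)\text{ is bad}\big).
\]
By Fubini's theorem and Lemma \ref{lem:MOM}, $\E W\leq\sum_{j\geq1}e^{-j}\sum_{m\geq1}e^{-m/24}\leq24$. Hence $W\leq24/\delta$ with probability at least $1-\delta$. Fix such a sample, and let $t\in T$.

Put $a_i=(t-t_{i-1})/\sigma_i$ and $g_i=(y_i-t)/\sigma_i$. On the $\sigma$-algebra generated by $y_1,\dots,y_j$, the density of $\PP_t$ with respect to $\QQ$ is
\[
\Lambda_j=\exp\Big(\sum_{i\leq j}\big(\inr{a_i,g_i}+\tfrac12\|a_i\|_2^2\big)\Big).
\]
Under $\PP_t$ the $g_i$ are independent standard Gaussian vectors, and $a_i$ is determined by $y_1,\dots,y_{i-1}$. Since $I_j=\sum_{i\leq j}\|a_i\|_2^2$, the sequence $\Lambda_je^{-I_j}$ is a nonnegative martingale with mean $1$. By Doob's maximal inequality,
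\begin{equation}\label{eq:doob}
\PP_t\big(\Lambda_j>20e^{I_j}\text{ for some }j\leq J\big)\leq1/20.
\end{equation}
On the other hand, $e^{I_j}\leq e^{-\ell-j+m_j/24}$. Therefore
\begin{align*}
\sum_{j=1}^J\PP_t\big((h_j,m_j)\text{ is bad},\ \Lambda_j\leq20e^{I_j}\big)
&\leq20e^{-\ell}\sum_{j=1}^J\E_\QQ\Big[e^{-j+m_j/24}\,\ind_{\{(h_j,m_j)\text{ is bad}\}}\Big]\\
&\leq20e^{-\ell}W\leq\frac{480}{10^4}.
\end{align*}
Together with \eqref{eq:doob}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Fix a sample as in Lemma \ref{lem:links} and let $t\in T$. Set
\[
S=\sum_{j=0}^J\frac{\|t-t_j\|_2^2}{\sigma_j}.
\]
By Lemma \ref{lem:area} with $\theta_j=\sigma_j$,
\[
\E_\omega S\leq D^2/\sigma_0+4w(T)+4\sigma_0\lesssim w(T)+D\sqrt\ell.
\]
On a set of seeds of probability at least $1-\frac1{10}-\frac1{20}>\frac34$, no pair $(h_j,m_j)$ is bad and $S\leq20\,\E_\omega S$. That set does not depend on the actions of the adversary.

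For such a seed, use that $\xi_t=(\xi_t-\xi_{t_J})+\sum_{j\leq J}h_j$ and that $m_j\geq4\eta N$. By Lemma \ref{lem:MOM},
\begin{align*}
|\Psi_\omega(t)-\E\xi_t|
&\leq\frac{8R}{\sqrt N}\Big(\sqrt N\|t-t_J\|_2+\sum_{j=1}^J\sqrt{m_j}\,\|t_j-t_{j-1}\|_2\Big)\\
&\leq\frac{8R}{\sqrt N}\Big(\frac{\|t-t_J\|_2^2}{\sigma_J}+N\sigma_J+\sum_{j=1}^J\frac{\|t_j-t_{j-1}\|_2^2}{\sigma_j}+\sum_{j=1}^J\sigma_jm_j\Big).
\end{align*}
The first term in the brackets is at most $S$, the second is at most $\sigma_0$, and the third is at most $6S$. For the fourth, note that
\[
\sum_{j=1}^J\sigma_jI_j\leq\sum_{i=1}^J\frac{2\|t-t_{i-1}\|_2^2}{\sigma_i}\leq4S,
\]
and hence $\sum_j\sigma_jm_j\lesssim S+\sigma_0\ell=S+D\sqrt\ell$. It follows that
\[
|\Psi_\omega(t)-\E\xi_t|\lesssim\frac{R}{\sqrt N}\big(w(T)+D\sqrt\ell\big),
\]
which is part (a).

For part (b), let $x$ be obtained by rounding the coordinates of $t$ towards zero to multiples of $D/\sqrt{dN}$, and set $t'=P_{D/\sqrt N}(x)\in T$. Then $\|t-t'\|_2\leq3D/\sqrt N$, so $|\E\xi_t-\E\xi_{t'}|\leq3RD/\sqrt N\leq\mathcal E$ if $c$ is large enough. Also, $t'$ takes at most $\Gamma=(2\sqrt{dN}+1)^d$ values.

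Draw $M=\lceil8\log(\Gamma/\delta)\rceil$ independent seeds, and let $\overline\Psi(t)$ be a median of $(\Psi_{\omega_m}(t'))_{m\leq M}$. Given a sample as in Lemma \ref{lem:links}, Hoeffding's inequality and the union bound show that with probability at least $1-\delta$, for every value of $t'$ more than half of the seeds belong to the set from part (a). On that event $\sup_{t\in T}|\overline\Psi(t)-\E\xi_t|\leq2\mathcal E$.
\end{proof}

\subsection{A geometric application}

Let $X$ be an isotropic log-concave random vector in $\R^d$, let $p\geq2$, and set $\mathcal K_p=\{z:\E|\inr{X,z}|^p\leq1\}$. In \cite[Section 4]{BM}, a sample is used to test membership in $\mathcal K_p$ along a prescribed set of directions. The same sample size suffices for a test that runs in polynomial time.

\begin{corollary}
Let $T\subset S^{d-1}$ be centrally symmetric and satisfy Assumption \ref{ass:oracle}. Let $0<\alpha<1$ and $N\geq c_1(p)w^2(T)/\alpha^2$. There is a functional $\overline\Psi$, computable in time polynomial in $d$ and $N$, for which, with probability at least $1-2\exp(-c_2(p)\alpha^2N)$,
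\[
(1-\alpha)\E|\inr{X,t}|^p\leq\overline\Psi(t)\leq(1+\alpha)\E|\inr{X,t}|^p\qquad\text{for every }t\in T.
\]
\end{corollary}

The membership test accepts $\lambda t$, for $\lambda\geq0$, when $\lambda^p\,\overline\Psi(t)\leq1$.

\begin{proof}
A nearest point to $y$ in $T\cup\{0\}$ is $\mathcal O(y)$ if $\inr{y,\mathcal O(y)}\geq1/2$, and is $0$ otherwise. By Borell's inequality, $\|\inr{X,z}\|_{L_q}\lesssim q\|z\|_2$ for $q\geq2$. It follows from H\"older's inequality that $\xi_t=|\inr{\cdot,t}|^p$ satisfies Assumption \ref{ass:class} on $T\cup\{0\}$, with $D=1$ and $R=c(p)$. Moreover, $w(T\cup\{0\})=w(T)\gtrsim1$, and $\E\xi_t\geq1$ for $t\in T$. Apply Theorem \ref{thm:mean}(b) with $\eta=0$ and $\delta=\exp(-c_2(p)\alpha^2N)$.
\end{proof}

\section{Bernoulli processes}\label{sec:bernoulli}

We turn to the proof of Theorem \ref{thm:bernoulli}, and assume \eqref{eq:normal}. Two changes are needed. The squared loss is replaced by a Lipschitz one, so that $b(T)$ appears instead of $w(T)$. And, as in \cite{LZ}, the noise is Cauchy, so that a large shift of a coordinate costs only a logarithmic amount of entropy.

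Set $\sigma_j=2^{-j}$, $J=\lceil\log_2(2d)\rceil$ and $H(x)=\sqrt{1+x^2}$. For $y\in\R^d$, let $\Pi_jy\in K$ minimize
\[
h\mapsto\sigma_j\sum_{i=1}^dH\Big(\frac{y(i)-h(i)}{\sigma_j}\Big)
\]
up to an additive error of $\sigma_j$. This function is convex and has a $\sigma_j^{-1}$-Lipschitz gradient. By \eqref{eq:FW}, $\Pi_jy$ can be computed using $O(4^j)$ calls to $\mathcal O$.

Let ${\rm clip}(x)$ be the nearest point to $x$ in $[-1,1]$. Given $y_0,\dots,y_{J-1}\in\R^d$, define $v_0=0$ and $v_{j+1}=v_j+\sigma_j\Delta_j$, where
\begin{equation}\label{eq:tracker}
\Delta_j(i)=\ind_{\{|y_j(i)-v_j(i)|\leq4\sigma_j\}}\,{\rm clip}\Big(\frac{(\Pi_jy_j)(i)-v_j(i)}{\sigma_j}\Big).
\end{equation}
Let $Z_0,\dots,Z_{J-1}$ be independent vectors with independent standard Cauchy coordinates. For $t\in K$, denote by $\PP_t$ and $\E_t$ the law and the expectation when $y_j=t+\sigma_jZ_j$.

\begin{tcolorbox}
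The Gaussian part of $t$ is $\Phi(t)=\E_t\,v_J$. The map $\Theta$ is a Monte Carlo approximation of $\Phi$.
\end{tcolorbox}

Fix $t\in K$ and put $x_j=(t-v_j)/\sigma_j$ and $a_j=(\Pi_jy_j-t)/\sigma_j$. Under $\PP_t$, coordinatewise,
\begin{equation}\label{eq:recursion}
\Delta_j=\ind_{\{|x_j+Z_j|\leq4\}}\,{\rm clip}(x_j+a_j)\qquad\text{and}\qquad x_{j+1}=2(x_j-\Delta_j).
\end{equation}

\begin{lemma}\label{lem:cauchy}
Set $\alpha_j=\E_t\sum_i\ind_{\{|Z_j(i)|\leq5\}}\min\{a_j^2(i),1\}$. Then $\sum_{j<J}\sigma_j\alpha_j\lesssim b(T)$.
\end{lemma}

\begin{proof}
Fix $z\in\R^d$ and set
\[
V(\sigma)=\max_{h\in K}\ \sigma\sum_{i=1}^d\Big(H(z(i))-H\Big(z(i)-\frac{h(i)-t(i)}\sigma\Big)\Big).
\]
Choosing $h=t$ shows that $V\geq0$. By the convexity of $H$,
\[
V(\sigma)\leq\max_{h\in K}\sum_iH'(z(i))(h(i)-t(i)).
\]
The function $H'$ is odd and bounded by $1$. Thus, when $z$ is a Cauchy vector, the contraction principle gives $\E V(\sigma)\leq b(T)$.

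The point $h=\Pi_j(t+\sigma_jz)$ attains $V(\sigma_j)$ up to $\sigma_j$. Write $a=(h-t)/\sigma_j$, and use $h$ as a candidate for $V(2\sigma_j)$. Then
\[
V(2\sigma_j)-V(\sigma_j)\geq\sigma_j\sum_{i=1}^d\Big(H(z(i))-2H\big(z(i)-\tfrac12a(i)\big)+H\big(z(i)-a(i)\big)\Big)-\sigma_j.
\]
For real $z$ and $a$, the expression $H(z)-2H(z-a/2)+H(z-a)$ vanishes at $a=0$. Its derivative in $a$ is $H'(z-a/2)-H'(z-a)$, which has the sign of $a$. If $|z|\leq5$ and $|a|\leq1$, the expression is at least $\frac{a^2}4\min_{[-6,6]}H''$. It is therefore at least $c\ind_{\{|z|\leq5\}}\min\{a^2,1\}$ for all $z$ and $a$.

Taking expectations,
\[
c\,\sigma_j\alpha_j\leq\E V(2\sigma_j)-\E V(\sigma_j)+\sigma_j.
\]
The sum of the right-hand sides is at most $b(T)+2\lesssim b(T)$.
\end{proof}

\begin{lemma}\label{lem:track}
Set $\psi(x)=\min\{x^2,|x|^{1/4}\}$ and $\varphi_j=\E_t\sum_i\psi(x_j(i))$. Then $\sum_{j\leq J}\sigma_j\varphi_j\lesssim b(T)$.
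\end{lemma}

\begin{proof}
Fix $j<J$ and $i$, and write $x,x',a,Z$ for $x_j(i),x_{j+1}(i),a_j(i),Z_j(i)$. There are three cases in \eqref{eq:recursion}.
\begin{enumerate}[(i)]
\item If $|x|>1$, then $|x'|\leq2(|x|+1)\leq4|x|$. Hence $\psi(x')\leq\sqrt2\,\psi(x)$.
\item If $|x|\leq1$ and $|x+Z|\leq4$, then $|Z|\leq5$ and $|x'|=2|{\rm clip}(x)-{\rm clip}(x+a)|\leq2\min\{|a|,2\}$. Hence $\psi(x')\leq16\cdot\ind_{\{|Z|\leq5\}}\min\{a^2,1\}$.
\item If $|x|\leq1$ and $|x+Z|>4$, then $|Z|>3$ and $x'=2x$. Hence $\psi(x')\leq4\psi(x)\ind_{\{|Z|>3\}}$.
\end{enumerate}
The variable $Z$ is independent of $x$, and $\PP(|Z|>3)\leq\frac2{3\pi}<\frac14$. Thus (i) and (iii) together contribute at most $\sqrt2\,\E_t\psi(x)$ to $\E_t\psi(x')$. Summing over $i$ gives $\varphi_{j+1}\leq\sqrt2\varphi_j+16\alpha_j$, that is,
\[
\sigma_{j+1}\varphi_{j+1}\leq2^{-1/2}\sigma_j\varphi_j+8\sigma_j\alpha_j.
\]
Since $\varphi_0\leq\|t\|_2^2\leq1$, the claim follows by summing over $j$ and using Lemma \ref{lem:cauchy}.
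\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernoulli}]
\emph{The $\ell_1$ part.} Fix a coordinate $i$. If $|x_j(i)|\leq1$ for every $j\leq J$, then $|t(i)-v_J(i)|\leq\sigma_J\leq1/d$. Otherwise, let $j$ be the first index for which $|x_j(i)|>1$. Then $j\geq1$, and since $|\Delta_l(i)|\leq1$ for every $l$,
\[
|t(i)-v_J(i)|\leq\sigma_{j-1}+\sum_{l\geq j-1}\sigma_l=6\sigma_j\leq6\sigma_j\psi(x_j(i)).
\]
By Lemma \ref{lem:track},
\begin{equation}\label{eq:l1}
\|t-\Phi(t)\|_1\leq\E_t\|t-v_J\|_1\leq1+6\sum_{j\leq J}\sigma_j\varphi_j\lesssim b(T).
\end{equation}

\emph{The Gaussian part.} By \eqref{eq:tracker}, $\Delta_j$ and $v_{j+1}$ are functions of $y_0,\dots,y_j$ that do not involve $t$. Let $\QQ$ be the law of $(y_j)_{j<J}$ when $y_j=v_j+\sigma_jZ_j$; it does not depend on $t$ either.

For a standard Cauchy variable $Z$ and $x\in\R$, Jensen's inequality gives
\[
\KL\big({\rm Law}(x+Z)\,|\,{\rm Law}(Z)\big)=\E\log\frac{1+(x+Z)^2}{1+Z^2}\leq\log\Big(1+\frac{x^2}2\Big)\leq c_1\psi(x).
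\]
By the chain rule, the relative entropy of $\PP_t$ with respect to $\QQ$, restricted to $y_0,\dots,y_j$, is at most $c_1\sum_{l\leq j}\varphi_l$.

Next, $|\Delta_j(i)|\leq\min\{1,|x_j(i)|+|x_{j+1}(i)|\}$ by \eqref{eq:recursion}, and therefore $\frac12\E_t\|\Delta_j\|_2^2\leq\varphi_j+\varphi_{j+1}$. For $g\in\R^d$ set
\[
L_j(g)=\log\E_\QQ\exp\big(\inr{g,\Delta_j}-\tfrac12\|\Delta_j\|_2^2\big).
\]
It follows from \eqref{eq:gibbs} and Lemma \ref{lem:track} that
\begin{align*}
\inr{g,\Phi(t)}=\sum_{j<J}\sigma_j\E_t\inr{g,\Delta_j}
&\leq\sum_{j<J}\sigma_j\Big(L_j(g)+\varphi_j+\varphi_{j+1}+c_1\sum_{l\leq j}\varphi_l\Big)\\
&\leq\sum_{j<J}\sigma_jL_j(g)+c_2\,b(T).
\end{align*}
The last expression does not depend on $t$. By Jensen's inequality and Fubini's theorem, $\E L_j(G)\leq0$. Hence
\begin{equation}\label{eq:width}
w(\Phi(K))\leq c_2\,b(T).
\end{equation}

\emph{The algorithm.} Given $t\in K$, round its coordinates towards zero to multiples of $1/d$, and let $t'$ be the image of the result under a $d^{-1/2}$-projection onto $K$. By \eqref{eq:approx}, $\|t-t'\|_2\leq2/\sqrt d$, so $\|t-t'\|_1\leq2$. The point $t'$ takes at most $\Gamma=(2d+1)^d$ values.

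Draw $M=\lceil8d^2\log(4d\Gamma/\beta)\rceil$ independent copies of $(Z_j)_{j<J}$. Let $\Theta t$ be the average of the $M$ vectors $v_J$ that are obtained from $y_j=t'+\sigma_jZ_j$. Computing it takes a number of operations that is polynomial in $d$ and $\log(1/\beta)$.

Since $\|v_J\|_\infty\leq2$, Hoeffding's inequality and the union bound show that with probability at least $1-2d\Gamma e^{-M/(8d^2)}\geq1-\beta/2$,
\[
\|\Theta t-\Phi(t')\|_\infty\leq1/d\qquad\text{for every }t\in K.
\]
On that event, $\|t-\Theta t\|_1\leq\|t'-\Phi(t')\|_1+3$ and $w(\Theta(K))\leq w(\Phi(K))+1$. The theorem follows from \eqref{eq:l1}, \eqref{eq:width} and \eqref{eq:normal}.
\end{proof}

\section{Further computational considerations}

We end by noting what the results do not cover.

Theorem \ref{thm:mean} evaluates the estimator at any given function, which is what \eqref{eq:BM} and the membership test require. It does not compute a single vector, or a covariance matrix, that is consistent with all these values; that is a separate optimization problem. Also, as in \cite{BM}, crude information on distances is assumed, and here it has to be presented in Euclidean form.

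Theorem \ref{thm:bernoulli} computes the decomposition of every point. It does not provide an optimization oracle for $\Theta(K)$, so Theorem \ref{thm:main} cannot be applied directly to that set.

Finally, for a finite set $T$, Theorem \ref{thm:main} constructs an optimal admissible sequence for ${\rm conv}(T)$ in time polynomial in $|T|$ and $d$. The analysis passes through the identity $w({\rm conv}(T))=w(T)$. It is therefore not the purely geometric treatment of convex hulls that Talagrand asks for in \cite{TalBook}.

\appendix

\section{The Median of Means}\label{sec:MOM}

\begin{proof}[Proof of Lemma \ref{lem:MOM}]
If $m>N$, then $|\MOM_m(h)-\E h|=|\E h|\leq\|h\|_{L_2}$ and the claim is obvious.

If $m\leq N$, each block contains at least $N/(2m)$ points. By Chebyshev's inequality, the uncorrupted average on a given block differs from $\E h$ by more than $8\|h\|_{L_2}\sqrt{m/N}$ with probability at most $1/32$. The blocks are independent, so by Hoeffding's inequality the pair is bad with probability at most $\exp(-2m(7/32)^2)\leq e^{-m/12}$.

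If the pair is not bad, fewer than $m/4$ of the uncorrupted averages are inaccurate. The adversary affects at most $\eta N\leq m/4$ blocks. Thus more than half of the observed averages are within $8\|h\|_{L_2}\sqrt{m/N}$ of $\E h$, and so is their median.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} J.-Y. Audibert and O. Bousquet. Combining PAC-Bayesian and generic chaining bounds. \emph{J. Mach. Learn. Res.}, 8:863--889, 2007.

\bibitem{Ball} K. Ball. Cube slicing in $\R^n$. \emph{Proc. Amer. Math. Soc.}, 97:465--473, 1986.

\bibitem{BFNPW} R. Baraniuk, S. Foucart, D. Needell, Y. Plan, and M. Wootters. Exponential decay of reconstruction error from binary measurements of sparse signals. \emph{IEEE Trans. Inform. Theory}, 63:3368--3385, 2017.

\bibitem{BM} D. Bartl and S. Mendelson. Uniform mean estimation via generic chaining. arXiv:2502.15116, 2025.

\bibitem{BM2} D. Bartl and S. Mendelson. Do we really need the Rademacher complexities? arXiv:2502.15118, 2025.

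\bibitem{BL} W. Bednorz and R. Lata{\l}a. On the boundedness of Bernoulli processes. \emph{Ann. of Math.}, 180:1167--1203, 2014.

\bibitem{BMM} W. Bednorz, R. Martynek, and R. Meller. A short proof of the Bernoulli decomposition theorem. arXiv:2609.21476, 2026.

\bibitem{BDOS} S. Borst, D. Dadush, N. Olver, and M. Sinha. Majorizing measures for the optimizer. arXiv:2012.13306, 2020.

\bibitem{CG} O. Catoni and I. Giulini. Dimension-free PAC-Bayesian bounds for the estimation of the mean of a random vector. arXiv:1802.04308, 2018.

\bibitem{CR} Y. Chu and M. Raginsky. Majorizing measures, codes, and information. In \emph{IEEE International Symposium on Information Theory}, 2023.

\bibitem{DL} J. Depersin and G. Lecu\'e. Optimal robust mean and location estimation via convex programs with respect to any pseudo-norms. arXiv:2102.00995, 2021.

\bibitem{DLP} J. Ding, J. R. Lee, and Y. Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.}, 175:1409--1471, 2012.

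\bibitem{Jaggi} M. Jaggi. Revisiting Frank--Wolfe: projection-free sparse convex optimization. In \emph{International Conference on Machine Learning}, 2013.

\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{LZ} J. Liu and I. Zadik. A Bayesian proof of the Bernoulli theorem. arXiv:2608.11031, 2026.

\bibitem{LM} G. Lugosi and S. Mendelson. Near-optimal mean estimators with respect to general norms. \emph{Probab. Theory Related Fields}, 175:957--973, 2019.

\bibitem{Newman} I. Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39:67--71, 1991.

\bibitem{PZ} R. Pathak and N. Zhivotovskiy. Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes. arXiv:2603.02714, 2026.

\bibitem{PVY} Y. Plan, R. Vershynin, and E. Yudovina. High-dimensional estimation with geometric constraints. \emph{Inf. Inference}, 6:1--40, 2017.

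\bibitem{Tal87} M. Talagrand. Regularity of Gaussian processes. \emph{Acta Math.}, 159:99--149, 1987.

\bibitem{TalBook} M. Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes: Decomposition Theorems}. Springer, second edition, 2021.

\bibitem{vH1} R. van Handel. Chaining, interpolation, and convexity. \emph{J. Eur. Math. Soc.}, 20:2413--2435, 2018.

\bibitem{vH2} R. van Handel. Chaining, interpolation and convexity II: the contraction principle. \emph{Ann. Probab.}, 46:1764--1805, 2018.

\bibitem{Zadik} I. Zadik. A Bayesian proof and interpretation of Talagrand's majorizing measure theorem. arXiv:2605.30321, 2026.

\end{thebibliography}

\end{document}
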